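\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[The uniqueness threshold for Vlasov--Maxwell]{The Sharp Threshold for Uniqueness of Bounded Solutions of the Relativistic Vlasov--Maxwell System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how regular the electromagnetic field must be for a bounded weak solution of the three-dimensional relativistic Vlasov--Maxwell system, with bounded momenta, to be unique. It is unique among all DiPerna--Lions solutions if the initial field is in $H^1$, or if the field is in $L^2([0,T];L^\infty)$. Both exponents are optimal: there are two bounded, compactly supported solutions with the same data whose fields lie in $C([0,1];H^s)\cap L^q([0,1];L^\infty)$ for every $s<1$ and every $q<2$.
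\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

A hot plasma in which collisions are rare is modelled by the relativistic Vlasov--Maxwell system. Global weak solutions with finite energy and a bounded distribution function were constructed by DiPerna and Lions in 1989 \cite{DL}. Whether they are determined by their data is a long-standing question; see \cite{Rein,BBN}.

For one species of particles the system reads
\begin{equation}\label{RVM}
\begin{gathered}
\partial_tf+\hat p\cdot\nabla_xf+(E+\hat p\times B)\cdot\nabla_pf=0,\\
\partial_tE=\nabla\times B-j,\quad \partial_tB=-\nabla\times E,\quad \nabla\cdot E=\rho,\quad\nabla\cdot B=0 .
\end{gathered}
\end{equation}
Here $x,p\in\R^3$, $p^0=\sqrt{1+|p|^2}$, $\hat p=p/p^0$, $\rho=\int f\,dp$ and $j=\int\hat pf\,dp$. We write $F=(E,B)$.

For the Vlasov--Poisson system, bounded solutions with compact support are unique \cite{Robert,Loeper}. Theorem \ref{Main} shows that for \eqref{RVM} this depends on the regularity of the field, and it locates the threshold. The symmetry
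\begin{equation}\label{scaling}
(f,F)\mapsto\big(\lambda^2f(\lambda t,\lambda x,p),\lambda F(\lambda t,\lambda x)\big)
\end{equation}
would suggest the spaces $\dot H^{1/2}$ and $L^1_tL^\infty_x$. The correct ones are $H^1$ and $L^2_tL^\infty_x$.

Our uniqueness argument is similar in outline to the proof of Strain and Wang \cite{SW} for the relativistic Landau equation, which follows Fournier \cite{Fournier} and goes back to Tanaka. They realize two weak solutions as the laws of coupled processes, factorize the relativistic kernel so that the coefficients are log-Lipschitz on average, and close an Osgood inequality for the Wasserstein distance. We too use a coupling and an Osgood inequality for \eqref{RVM}. There is now no noise, and we factorize the elliptic operator attached to a uniformly moving charge.

The main difficulties are that Maxwell's equations gain no derivative, that the force need not be continuous, and that a competing solution may contain arbitrarily energetic particles. The resulting inequality has a coefficient which is \emph{quadratic} in the field. Our counterexample is built from this quadratic effect.

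\subsection{The literature}
Glassey and Strauss \cite{GS} proved in 1986 that classical solutions persist while the momenta stay bounded. Other proofs were given in \cite{KS,BGP}. The 2026 preprint \cite{OpenAI} obtains global classical solutions for all smooth data with compactly supported $f_0$; we do not use it. Jabin and Masmoudi \cite{JM} constructed in 2015 a unique flow in a prescribed rough vacuum field.

The closest result is due to Cheverry and Ibrahim \cite{CI}, whose 2023 preprint gives local existence and uniqueness for data in $L^\infty\times H^1\times H^1$ with bounded momentum support. Local solvability in that class is therefore not new. On the positive side we add uniqueness among all weak solutions, including those with unbounded momenta, the criterion $F\in L^2_tL^\infty_x$, and a Wasserstein stability estimate. On the negative side we show that $H^1$ cannot be lowered.

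For Vlasov--Poisson, Robert \cite{Robert} treated compactly supported solutions in 1997. (As we recall, that note also indicates an extension to \eqref{RVM}; we have not been able to consult its hypotheses.) In 2006 Loeper \cite{Loeper} used optimal transport to require only $\rho\in L^\infty$, and Miot \cite{Miot} allowed logarithmic singularities. Loeper's method was applied to the Vlasov--Darwin system in \cite{SA} and to the non-relativistic limit of \eqref{RVM} in \cite{BH}. Non-uniqueness for Vlasov--Poisson is the subject of the recent preprint \cite{VP}. By Loeper's theorem, such examples cannot consist of bounded, compactly supported solutions.

Several of our tools are borrowed. The gain of a derivative for particles slower than light underlies \cite{GS,KS,BGP,JM}. The change of variables in Lemma \ref{waves} is Pallard's \cite{Pallard}. Large Lebesgue exponents are used as in Yudovich \cite{Yud}, maximal functions as in \cite{HMMM}, and a logarithmic weight on positions as in Iacobelli \cite{Iac}. The counterexample uses the classical ponderomotive force \cite{GM} and Arnold's cat map. It realizes Lorenz's picture \cite{Lorenz} of an error that climbs through infinitely many scales in finite time.

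\subsection{Notations}
We set $z=(x,p)$ and
\[
\M F=(\nabla\times B,-\nabla\times E),\qquad \ell_pF=E+\hat p\times B,\qquad J=(j,0).
\]
Then $\partial_tF=\M F-J$, and $e^{t\M}$ is unitary on each $H^s$. We write $\|\cdot\|_r$ for the $L^r$ norm, $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing, and
\[
\|u\|_Y=\sup_{2\le r<\infty}\|u\|_r/r .
\]
The function $\phi_\kappa$ is a standard mollifier in $x$, supported in $|x|\le\kappa$. For probability densities on $\R^6$ we use the truncated Wasserstein distance
\[
\mathcal W(f,\tilde f)^2=\min_{Z\sim f,\ \tilde Z\sim\tilde f}\E\big[1\wedge|Z-\tilde Z|^2\big].
\]
As usual, $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$.

\subsection{Weak solutions to \eqref{RVM}}
\begin{definition}
A weak solution on $[0,T]$ is a pair $0\le f\in L^\infty([0,T]\times\R^6)$, $F\in L^\infty([0,T];L^2)$, continuous in time with values in distributions, which solves \eqref{RVM} in distributions and satisfies
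\[
\mathcal E(t):=\int p^0f_t\,dz+\tfrac12\|F_t\|_2^2\le\mathcal E(0)<\infty\qquad(0\le t\le T).
\]
It has bounded momenta if, for some $R\ge1$, $f$ vanishes for $|p|>R$.
\end{definition}

The solutions of \cite{DL,Rein} are weak solutions in this sense. Splitting the $p$-integral at an optimal radius gives
\begin{equation}\label{interp}
\sup_t\|\rho_t\|_{4/3}+\sup_t\Big\|\int f_t\,\frac{dp}{p^0}\Big\|_2\le C(\|f\|_\infty,\mathcal E(0)).
\end{equation}
If the momenta are bounded, then $j\in L^\infty_tL^2_x$. In that case energy is conserved automatically: use Duhamel's formula for $F$ and test the Vlasov equation with $p^0$.

\subsection{Main results}
We compare an arbitrary weak solution with a weak solution $(\tilde f,\tilde F)$ such that
\begin{equation}\label{hyp}
\tilde f=0\text{ for }|p|>R,\quad\text{and either }\tilde F_0\in H^1\text{ or }\tilde F\in L^2([0,T];L^\infty).
\end{equation}

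\begin{proposition}[Main differential inequality]\label{MainIneq}
Let $(f,F)$ and $(\tilde f,\tilde F)$ be weak solutions of mass one, and assume \eqref{hyp}. Put $\mathcal D(t)=\mathcal W(f_t,\tilde f_t)+\|F_t-\tilde F_t\|_2$, and let $\delta\in(0,1]$ satisfy
\[
\mathcal D(0)+\Big(\int_{|p|>R+1}p^0f_0\,dz\Big)^{1/2}\le\delta .
\]
There is an absolutely continuous $\varrho:[0,T]\to(0,e^{-2}]$ with
\[
\mathcal D\le C\varrho^{1/5},\qquad\varrho(0)\le C\delta^{4/5},\qquad\varrho'\le Ca(t)^2\varrho\log(1/\varrho).
\]
Here $a\in L^2(0,T)$ depends only on $(\tilde f,\tilde F)$. The constant $C$ depends only on $T$, $(\tilde f,\tilde F)$, and upper bounds for $\|f\|_\infty$ and $\mathcal E(0)$.
\end{proposition}

\begin{theorem}[Main Theorem]\label{Main}
\textup{(i)} A weak solution satisfying \eqref{hyp} is the only weak solution on $[0,T]$ with its initial data. In the setting of Proposition \ref{MainIneq}, $\sup_t\mathcal D(t)\le C\delta^\theta$, where $\theta>0$ has the same dependence as $C$. Every datum that obeys the divergence constraints, with $F_0\in H^1$ and with $0\le f_0\in L^1\cap L^\infty$ of bounded momentum support, has such a solution for some $T>0$.

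\textup{(ii)} There are two weak solutions $(f,F)$ and $(\tilde f,\tilde F)$ on $[0,1]$ with the same initial data, such that $f$ and $\tilde f$ are bounded and compactly supported,
\[
F,\tilde F\in C([0,1];H^s)\cap L^q([0,1];L^\infty)\qquad\text{for all }s<1\text{ and }1\le q<2,
\]
and $f_t\ne\tilde f_t$ along a sequence of times tending to $0$. For any given $s<1$, the size $\|f_0\|_\infty+\|F_0\|_{H^s}$ can be made arbitrarily small.
\end{theorem}

Both solutions in (ii) conserve energy. We make no claim that the momenta stay bounded for all time for the rough data in (i).

\subsection{A summary of the argument}
\begin{itemize}
\item Each weak solution is the law of a random characteristic. We couple two of them, and discount a particle once it has felt a large difference of fields. The energy inequality accounts for the discounted particles.
\item From the difference of the fields we subtract the field carried along by the charges. From the difference of the momenta we subtract a primitive of the force along free motion. Each subtraction gains one derivative.
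\item For (ii), a train of short light pulses of frequency $\lambda$ acts on a tiny cloud of particles like $N$ iterates of the cat map. It magnifies displacements exponentially in $N$, at a cost of only $N^C\lambda^{s-1}$ in $H^s$.
\item We place infinitely many such amplifiers near a light ray. The radiation of each cloud displaces the next, larger one. A perturbation introduced at an arbitrarily small scale therefore reaches a fixed scale.
\end{itemize}

\section{Stochastic representation}\label{secRep}

\subsection{Decomposition of the field}
Let $\Pi$ be the projection of $(E,B)$ onto pairs of divergence-free fields. Since $|\hat p|<1$, the operator $\Delta_p=\Delta_x-(\hat p\cdot\nabla_x)^2$ is elliptic in $x$. On the range of $\Pi$ we have $\M^2=\Delta$, and hence
\begin{equation}\label{factor}
\Delta_p=(\M+\hat p\cdot\nabla)(\M-\hat p\cdot\nabla).
\end{equation}
Define two Fourier multipliers of degree $-1$, the second acting on scalars:
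\[
\mathcal R_p=(\M-\hat p\cdot\nabla)\Delta_p^{-1}\Pi,\qquad
\mathcal H_p=\big(\nabla-\hat p\,(\hat p\cdot\nabla),\ \hat p\times\nabla\big)\Delta_p^{-1}.
\]
The kernel $h(x,p)$ of $\mathcal H_p$ is the field of a uniformly moving charge. It satisfies $|h|\le C_R|x|^{-2}$ for $|p|\le R$.

\begin{proposition}\label{algebra}
The two components of $\mathcal H_pu$ have divergences $u$ and $0$, and
\begin{equation}\label{Hid}
(\M+\hat p\cdot\nabla)\mathcal H_pu=(\hat pu,0).
\end{equation}
If $F\in L^\infty_tL^2_x$ solves Maxwell's equations with sources $\rho,j\in L^\infty_tL^2_x$, then
\begin{equation}\label{Gid}
\ell_pF=(\partial_t+\hat p\cdot\nabla)G+H,
\end{equation}
where $G=\ell_p\mathcal R_pF$ and $H=\ell_p\mathcal R_pJ+\nabla\Delta^{-1}\rho$.
\end{proposition}

\begin{proof}
The statements on $\mathcal H_p$ follow by direct computation, using $\nabla\times(\hat p\times\nabla\varphi)=\hat p\Delta\varphi-(\hat p\cdot\nabla)\nabla\varphi$. By \eqref{factor}, $(\partial_t+\hat p\cdot\nabla)\mathcal R_pF=\Pi F-\mathcal R_pJ$. The constraints give $F=\Pi F+(\nabla\Delta^{-1}\rho,0)$, and \eqref{Gid} follows.
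\end{proof}

To evaluate these functions at a random momentum we use the space $\XX=H^3(\{|p|<R\})$, which embeds in $C^1(\{|p|\le R\})$. For $\psi=\psi(x,p)$, let $\psi^\sharp$ be the Hardy--Littlewood maximal function of $x\mapsto\|\nabla_x\psi(x,\cdot)\|_\XX$. For $x,y$ outside a null set one has the standard inequalities
\begin{equation}\label{max}
\|\nabla_x\psi(x)\|_\XX\le\psi^\sharp(x),\qquad\|\psi(x)-\psi(y)\|_\XX\lesssim|x-y|\big(\psi^\sharp(x)+\psi^\sharp(y)\big).
\end{equation}
Let $\psi=\mathfrak m(D,p)u$, where the symbol $\mathfrak m(k,p)$ is smooth for $k\ne0$ and homogeneous of degree $-1$ in $k$. Then
\begin{equation}\label{CZ}
\|\psi\|_{L^6(\XX)}\lesssim\|u\|_2,\qquad\|\psi^\sharp\|_r\lesssim r\|u\|_r\quad(2\le r<\infty).
\end{equation}
To see this, apply the Sobolev and Calder\'on--Zygmund inequalities to $\partial_p^\beta\psi(\cdot,p)$ for $|\beta|\le3$. Then use Minkowski's inequality in $p$ and the maximal theorem, whose constant is uniform for $r\ge2$.

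\begin{proposition}\label{decomp}
Let $f$ and $k$ vanish for $|p|>R$ and be bounded, uniformly in $t$, in $L^1\cap L^\infty$ and $L^1\cap L^2$ respectively. Suppose $\partial_tf+\hat p\cdot\nabla_xf+\nabla_p\cdot k=0$. Put $\mathcal C=\int\mathcal H_pf\,dp$ and $\sigma=\sum_i\int(\partial_{p_i}\mathcal H_p)k_i\,dp$. Then $\mathcal C$ is bounded in $H^1\cap L^\infty$, $\sigma=\Pi\sigma$ is bounded in $H^1$, and
\begin{equation}\label{Duh}
-\int_0^te^{(t-s)\M}J_s\,ds=\mathcal C_t-e^{t\M}\mathcal C_0-\int_0^te^{(t-s)\M}\sigma_s\,ds .
\end{equation}
\end{proposition}

\begin{proof}
Multipliers of degree $-1$ map $L^{6/5}\cap L^2$ to $H^1$, and the bound on $h$ gives $\mathcal C\in L^\infty$. The divergences of $\mathcal H_pu$ do not depend on $p$, so $\sigma=\Pi\sigma$. Finally \eqref{Hid} gives $(\partial_t-\M)\mathcal C=-J+\sigma$.
\end{proof}

This applies to any weak solution with bounded momenta, with $k=f\ell_pF$.

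\subsection{Stochastic representation and weak solutions}
We use the superposition principle \cite[Theorem 3.4]{AC}. It says that a narrowly continuous curve of probability measures solving $\partial_t\mu+\nabla\cdot(b\mu)=0$, with $\iint|b|(1+|z|)^{-1}d\mu_t\,dt<\infty$, is the family of laws of a random absolutely continuous solution of $\dot Z=b(t,Z)$.

For a weak solution of \eqref{RVM} the integrability condition follows from \eqref{interp}. Testing with cutoffs, the same bound gives conservation of mass and narrow continuity. In the setting of Proposition \ref{MainIneq} we thus obtain processes $Z=(X,P)$ and $\tilde Z=(\tilde X,\tilde P)$, with laws $f_t$ and $\tilde f_t$, such that
\begin{equation}\label{ODE}
\dot X=V:=P/P^0,\qquad\dot P=\ell_PF(t,X),
\end{equation}
and likewise with tildes. By disintegrating the two path laws over the initial point, we couple them so that $(Z_0,\tilde Z_0)$ is optimal for $\mathcal W(f_0,\tilde f_0)$.

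Put $\xi=X-\tilde X$, $\eta=P-\tilde P$, and
\[
\zeta_t=|Z_0-\tilde Z_0|+\int_0^t|E-\tilde E|(s,X_s)\,ds,\qquad\chi_t=(1-\zeta_t^2)_+,\qquad\Omega_t=\{\zeta_t<1\}.
\]
Almost surely $\zeta_T<\infty$, by \eqref{interp} and the continuity of $P$. The events $\Omega_t$ decrease with $t$. For a random variable $\Theta$ we write $|\Theta|_t=(\E[\one_{\Omega_t}|\Theta|^2])^{1/2}$. We also set
\[
m(t)=\E[1-\chi_t]=\E[1\wedge\zeta_t^2],\qquad\mathsf e(t)=\|F_t-\tilde F_t\|_2 .
\]

\subsection{Outline of the rest of the article}
Section \ref{secCoef} bounds the coefficients of the reference solution, and Section \ref{secInt} compares the two solutions along the coupling. Proposition \ref{MainIneq} is proved in Section \ref{secIneq}. The amplifiers are built in Section \ref{secAmp} and analyzed in Section \ref{secProp}. Section \ref{secEnd} concludes.

\section{Estimates of the coefficients $G$ and $H$}\label{secCoef}

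Free waves with $H^1$ data need not lie in $L^2_tL^\infty_x$. The next lemma provides two substitutes.

\begin{lemma}\label{waves}
Let $u=e^{\pm it|D|}u_0$ with $u_0\in H^1$. Then $\|u\|_{L^2([0,T];Y)}\le C_T\|u_0\|_{H^1}$. If moreover $u_0\in H^3$, and $X$ is a curve with $\dot X=P/P^0$ and $P^0\le b$ on $[0,T]$, then
\[
\int_0^T|u(t,X_t)|^2dt\le C\log(2b)\|u_0\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
Let $u=\sum_{k\ge0}u^k$ be the Littlewood--Paley decomposition and put $c_k=2^k\|u^k(0)\|_2$. At frequency $2^k$ the kernel of the propagator is $O(2^{3k}(1+2^k|t|)^{-1})$. The $TT^*$ argument therefore gives $\int_0^T\|u^k\|_\infty^2dt\lesssim(k+1)c_k^2$. By interpolation, $\|u^k\|_r\le2^{-2k/r}(\|u^k\|_\infty+c_k)$. Since $\sum_k(k+1)2^{-4k/r}\lesssim r^2$, the Cauchy--Schwarz inequality yields
\[
\|u(t)\|_Y^2\lesssim\sum_k\frac{(\|u^k(t)\|_\infty+c_k)^2}{k+1}.
\]
Integrating in time proves the first claim.

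For the second, note that $|X_t+t\omega-X_0|\le2t$ for $\omega\in\mathbb S^2$. Kirchhoff's formula then gives
\[
|u(t,X_t)|\le t\int_{\mathbb S^2}\Theta(X_t+t\omega)\,d\omega,\qquad\Theta=\frac{|u_0|}{|\cdot-X_0|}+|\nabla u_0|+\big||D|u_0\big|.
\]
By Hardy's inequality, $\|\Theta\|_2\lesssim\|u_0\|_{H^1}$. The map $(t,\omega)\mapsto X_t+t\omega$ is injective for $t>0$, because $\sup|\dot X|<1$, and its Jacobian is $t^2(1+\dot X\cdot\omega)$. We conclude by Cauchy--Schwarz in $\omega$, since $\int(1+\dot X\cdot\omega)^{-1}d\omega\lesssim\log(2b)$.
\end{proof}

Until the end of Section \ref{secIneq}, $G$ and $H$ are the functions in \eqref{Gid} for $\tilde F$.

\begin{proposition}\label{coef}
Assume \eqref{hyp} and let $g=|\tilde F|+G^\sharp+H^\sharp$. Then $a(t)=1+\|g_t\|_Y$ belongs to $L^2(0,T)$. For every curve with $\dot X=P/P^0$ and $P^0\le b$ on $[0,t]$, and uniformly in $\kappa$,
\begin{equation}\label{trace}
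\int_0^t|\phi_\kappa*\tilde F|(s,X_s)\,ds\le C\sqrt{t\log(2b)} .
\end{equation}
\end{proposition}

\begin{proof}
Since $\tilde\rho$ and $\tilde\jmath$ are bounded in $L^1\cap L^\infty$, \eqref{CZ} shows that $H^\sharp$ is bounded in $Y$. If $\tilde F\in L^2_tL^\infty_x$, then \eqref{CZ} gives $\|G^\sharp\|_Y\lesssim\|\tilde F\|_2+\|\tilde F\|_\infty$, and \eqref{trace} is immediate.

If $\tilde F_0\in H^1$, then by \eqref{Duh}
\[
\tilde F_t=\mathcal C_t+e^{t\M}(\tilde F_0-\mathcal C_0)-\int_0^te^{(t-s)\M}\sigma_s\,ds .
\]
The term $\mathcal C$ is bounded in $L^2\cap L^\infty$ and is treated as before. The fields $\tilde F_0-\mathcal C_0$ and $\sigma_s$ are divergence free and bounded in $H^1$. Their evolutions are thus sums of half-waves with $H^1$ data. This remains true after applying the bounded multipliers $\nabla\partial_p^\beta(\ell_p\mathcal R_p)$. Apply Lemma \ref{waves} for each $p$ and $s$, and finish with Minkowski's inequality and the maximal theorem.
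\end{proof}

\section{Estimates along the coupling}\label{secInt}

\begin{lemma}\label{good}
Almost surely on $\Omega_t$ we have $P^0_s+|\xi_s|+|\eta_s|\le C$ for $s\le t$. For every function $u$ on $\R^3$,
\begin{equation}\label{dens}
\E[\one_{\Omega_t}|u(X_t)|]+\E|u(\tilde X_t)|\lesssim\|u\|_1 .
\end{equation}
Moreover $|\dot\chi|_t\lesssim\mathsf e$ and $m'=\E|\dot\chi|\lesssim\sqrt m\,\mathsf e$.
\end{lemma}

\begin{proof}
The law of $X_s$ is absolutely continuous. By Fatou's lemma, \eqref{trace} therefore holds almost surely with $\tilde F$ in place of $\phi_\kappa*\tilde F$. On $\Omega_t$ we have $|P_0|\le R+1$. Since $\frac d{ds}P^0=V\cdot E$, the finite number $b=\sup_{s\le t}P_s^0$ satisfies $b\le R+3+C\sqrt{\log(2b)}$. Hence $b\le C$. Also $|\xi_s|\le1+2T$.

Now \eqref{dens} follows because $f$ and $\tilde f$ are bounded. The last two bounds follow from \eqref{dens} and the identity $-\dot\chi=2\zeta\one_{\Omega_t}|E-\tilde E|(t,X)$.
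\end{proof}

We write $\gamma=g(t,X_t)+g(t,\tilde X_t)$, so that $|\dot{\tilde P}|\lesssim\gamma$. For $\psi=\psi(x,p)$ we write
\[
[\psi]=\psi(X,\tilde P)-\psi(\tilde X,\tilde P).
\]
Both terms are evaluated at $\tilde P$, so only the acceleration of the reference particle will appear when we differentiate.

\begin{proposition}[Estimate of the fields]\label{fields}
Let
\[
\Gamma_t=\E\big[\chi_t\big(h(\cdot-X_t,\tilde P_t)-h(\cdot-\tilde X_t,\tilde P_t)\big)\big],\qquad U=F-\tilde F-\Gamma .
\]
Let $\rho^*_t\le\rho_t$ be the density of $\E[(1-\chi_t)\delta_{X_t}]$. Then $\|\Gamma_t\|_2\lesssim|\xi_t|_t$, and
\begin{multline}\label{Uineq}
\|U_t\|_2^2\le\|U_0\|_2^2+2\E[(1-\chi_0)P_0^0]\\
+C\int_0^t\Big\{m'+\|U\|_2\big(|\eta|_s+|\gamma\xi|_s+\mathsf e+\sqrt m\big)+\int\rho^*(1+g)\,dx\Big\}ds .
\end{multline}
\end{proposition}

\begin{proof}
For a test field $\varphi=(\varphi_E,\varphi_B)$ put $\psi_\varphi(y,p)=\int h(x-y,p)\cdot\varphi(x)\,dx$. Then $\langle\Gamma,\varphi\rangle=\E(\chi[\psi_\varphi])$. By \eqref{max}, \eqref{CZ} and \eqref{dens}, this is $O(|\xi|_t\|\varphi\|_2)$. The bound on $h$ and \eqref{dens} also give $\|\Gamma\|_\infty\lesssim1$.

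Identity \eqref{Hid} reads $\hat p\cdot\nabla_y\psi_\varphi=-\psi_{\M\varphi}-\hat p\cdot\varphi_E$. We differentiate $\E(\chi[\psi_\varphi])$ along the paths and add the equation for $\tilde F$. With $W=\tilde F+\Gamma$ and $J_\chi=(\E[\chi V\delta_X],0)$, the result is $\partial_tW=\M W-J_\chi+S$, where
\begin{multline*}
\langle S,\varphi\rangle=\E\Big(\chi(V-\tilde V)\cdot\big(\varphi_E(X)+\nabla_y\psi_\varphi(X,\tilde P)\big)-(1-\chi)\tilde V\cdot\varphi_E(\tilde X)\\
+\dot\chi[\psi_\varphi]+\chi\dot{\tilde P}\cdot[\nabla_p\psi_\varphi]\Big).
\end{multline*}
We have $|V-\tilde V|\le|\eta|$. We use the $L^6$ bound in \eqref{CZ} for the term with $\dot\chi$, and \eqref{max} for the other terms containing $\psi_\varphi$. Lemma \ref{good} then gives
\[
\|S\|_2\lesssim|\eta|_t+\sqrt m+\mathsf e+|\gamma\xi|_t .
\]
In particular $S\in L^1_tL^2_x$, and $J_\chi\in L^\infty_tL^2_x$ by \eqref{dens}. Therefore
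\[
\tfrac{d}{dt}\tfrac12\|W\|_2^2=\langle W,S-J_\chi\rangle,\qquad\tfrac d{dt}\langle F,W\rangle=\langle F,S-J_\chi\rangle-\langle J,W\rangle .
\]
Both identities follow by mollifying in $x$. The last term passes to the limit because $J\in L^\infty_tL^{4/3}_x$ and $W\in L^2_tL^4_x$.

Next, $\E P_t^0\ge\E[\chi_tP_t^0]$ and $\frac d{dt}\E[\chi P^0]=\E[\dot\chi P^0]+\langle J_\chi,F\rangle$. The energy inequality thus gives
\[
\tfrac12\|F_t\|_2^2\le\tfrac12\|F_0\|_2^2+\E[(1-\chi_0)P_0^0]+\int_0^t\big(Cm'-\langle J_\chi,F\rangle\big)ds .
\]
Insert these three relations in the expansion of $\frac12\|F-W\|_2^2$. The integrand becomes $Cm'-\langle U,S\rangle+\langle J-J_\chi,W\rangle$. Since $|J-J_\chi|\le\rho^*$ and $|W|\le g+C$, we obtain \eqref{Uineq}.
\end{proof}

\begin{proposition}[Estimate of the momenta]\label{momenta}
Let $Q=\eta-[G]$. Then
\begin{equation}\label{Qineq}
|Q_t|_t\le|Q_0|_0+C\int_0^t\big(\mathsf e+|\gamma\eta|_s+|\gamma\xi|_s+|\gamma^2\xi|_s\big)ds .
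\end{equation}
Furthermore $|[G]|_t\lesssim|\gamma\xi|_t$ and $|[G]|_t\lesssim|\xi|_t^{2/5}$.
\end{proposition}

\begin{proof}
By \eqref{ODE}, $\dot\eta=\ell_P(F-\tilde F)(X)+(V-\tilde V)\times\tilde B(X)+[\ell_p\tilde F]$. By \eqref{Gid},
\[
\tfrac d{dt}[G]=[\ell_p\tilde F]-[H]+(V-\tilde V)\cdot\nabla_xG(X,\tilde P)+\dot{\tilde P}\cdot[\nabla_pG].
\]
To justify this, write it in integrated form for $\phi_\kappa*G$, which is $C^1$. As $\kappa\to0$, the mollifications of $G,H$ converge in $L^6(\XX)$, those of $\nabla_xG$ in $L^2(\XX)$, and those of $\tilde F$ in $L^2$. By \eqref{dens}, every term converges in $L^1(\Omega_t)$.

Subtract the two equations and use \eqref{max} and $\Omega_t\subset\Omega_s$. This proves \eqref{Qineq}, and \eqref{max} also gives the first bound on $[G]$. By \eqref{CZ} with $r=2$, $[G]$ is $O(|\xi|_t)$ in $L^1(\Omega_t)$ and $O(1)$ in $L^6(\Omega_t)$. Interpolation gives the second bound.
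\end{proof}

\section{The main differential inequality}\label{secIneq}

\begin{proof}[Proof of Proposition \ref{MainIneq}]
Let $\mathsf u(t)$ and $\mathsf q(t)$ be the right-hand sides of \eqref{Uineq} and \eqref{Qineq}. Let $\mathsf x(t)=|\xi_0|_0+\int_0^t|\eta|_s\,ds$, so that $|\xi_t|_t\le\mathsf x(t)$. The functions
\[
\alpha=\mathsf x^2,\qquad\beta=\mathsf q^2+\mathsf u+m+\delta^2
\]
are absolutely continuous and nondecreasing.

\emph{Step 1.} We claim that for almost every $t$ the following holds. If $0<\eps\le1/e$, $L=\log(1/\eps)$ and $L^2\alpha+\beta\le\eps^2$, then
\begin{equation}\label{claim}
L^2\alpha'+\beta'\lesssim a^2L\eps^2 .
\end{equation}
Take $r=8L$ and $g^*=g\one_{\{g>ear\}}$. Since $\|g\|_r\le ar$, we have
\[
g\le8eaL+g^*,\qquad\|g^*\|_4\le ear\,e^{-r/4}\lesssim aL\eps^2\le a\eps .
\]
By assumption $|\xi|_t\le\eps/L$, while $|Q|_t$, $\|U\|_2$ and $\sqrt m$ are at most $\eps$. Hence $\mathsf e\lesssim\eps$ and $m'\lesssim\eps^2$. Since $\xi$ and $\eta$ are bounded on $\Omega_t$, \eqref{dens} gives in turn
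\[
|\gamma\xi|_t\lesssim a\eps,\qquad|\gamma^2\xi|_t\lesssim a^2L\eps,\qquad|\eta|_t\le|Q|_t+|[G]|_t\lesssim a\eps,\qquad|\gamma\eta|_t\lesssim a^2L\eps .
\]
Finally,
\[
\int\rho^*(1+g)\,dx\lesssim aLm+\|\rho\|_{4/3}\|g^*\|_4\lesssim aL\eps^2 .
\]
Thus $\mathsf x'\lesssim a\eps$, $\mathsf q'\lesssim a^2L\eps$ and $\mathsf u'\lesssim aL\eps^2$. This proves \eqref{claim}.

\emph{Step 2.} Let $L(s)=\max\{1,\frac12\log(1/s)\}$ and define $\varrho_*(t)>0$ by
\[
\varrho_*=L(\varrho_*)^2\alpha+\beta .
\]
Because $L$ is nonincreasing, this determines a nondecreasing function $\varrho_*\ge\delta^2$. For $s<t$,
\[
\varrho_*(t)-\varrho_*(s)\le L(\varrho_*(t))^2\big(\alpha(t)-\alpha(s)\big)+\beta(t)-\beta(s).
\]
So $\varrho_*$ is absolutely continuous. By \eqref{claim} with $\eps^2=\varrho_*$, the function $\varrho=\min\{\varrho_*,e^{-2}\}$ satisfies the stated differential inequality.

\emph{Step 3.} At time zero, $m(0)\le\delta^2$ and $\E[(1-\chi_0)P_0^0]\le(R+2)m(0)+\delta^2$. Propositions \ref{fields} and \ref{momenta} give $\alpha(0)\le\delta^2$ and $\beta(0)\lesssim\delta^{4/5}$. Since $L(\varrho_*)\le L(\delta^2)$, we get $\varrho(0)\lesssim\delta^{4/5}$. Lastly $\mathbb P(\Omega_t^c)\le m$, so
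\[
\mathcal D^2\lesssim m+|\xi|_t^2+|\eta|_t^2+\mathsf e^2\lesssim\alpha+\beta+\alpha^{2/5}.
\]
This is $O(\varrho^{2/5})$ when $\varrho_*\le e^{-2}$. Otherwise we use that $\mathcal D$ is bounded.
\end{proof}

\section{A chain of amplifiers}\label{secAmp}

The notation introduced from here on is independent of that in Sections \ref{secCoef}--\ref{secIneq}.

\subsection{The regularized system}
Replace $\rho$ and $j$ in Maxwell's equations by $\phi_\kappa*\rho$ and $\phi_\kappa*j$, and take $F_0\in H^3$. The function
\[
\phi_\kappa*j=\int V(t,z)\,\phi_\kappa(\cdot-X(t,z))\,f_0(z)\,dz
\]
is bounded in $H^3$. It is Lipschitz in $f_0\in L^1$ and in the characteristics, for the uniform norm. Picard iteration therefore gives a unique global solution, as in \cite{Rein,Golse}. The flow preserves Lebesgue measure. On bounded time intervals it is Lipschitz in $z$ and continuous in the data, with bounds that depend on $\kappa$.

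\begin{lemma}\label{compact}
Consider regularized solutions on $[0,T]$ with $\kappa\to0$ and uniformly bounded momenta. Suppose their data are bounded in $(L^1\cap L^\infty)\times H^{1/2}$. Then a subsequence converges, weakly at each time, to a weak solution with bounded momenta. This remains true if part of the particles feel an additional force, depending only on $t$, which tends to zero uniformly.
\end{lemma}

\begin{proof}
The fields are bounded in $L^2$ by Duhamel's formula, and then in $H^{1/2}$ by \eqref{Duh}. Their time derivatives are bounded in $H^{-1}$, so they are precompact in $C_tL^2_{\rm loc}$. The densities are bounded, and equicontinuous in time with values in distributions. Hence we can pass to the limit in the equations. The limit conserves energy because its momenta are bounded.
\end{proof}

\subsection{A lens made of light}
A weak pulse with vector potential $a\A$ changes the momentum of a slow particle at $y$ by about $-a^2\nabla\Phi(y)$, where
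\[
\Phi(y)=\tfrac12\int_\R|\A(s,y)|^2ds .
\]
We want this kick to be a sawtooth function. Let $\Sigma_N(c)$ be the set of $y\in\R^3$ having a coordinate within distance $cN^{-200}$ of $\mathbb Z+\frac12$.

\begin{lemma}\label{lens}
For every large $N$ there are $S\in[N^3,N^C]$ and a smooth divergence-free solution $\A=\A_N$ of the wave equation such that
\begin{equation}\label{Abound}
|\partial^\beta\A(s,y)|\le\frac{N^C}{1+|y|}\one_{\{||y|-|s+2S||\le S\}}\qquad(|\beta|\le3).
\end{equation}
For $|y|\le N^3$ we have $|\nabla\Phi(y)|\le1$. If in addition $y\notin\Sigma_N(1)$, then $|\nabla^2\Phi(y)+\mathrm{Id}|\le N^{-2}$.
\end{lemma}

\begin{proof}
Let $\varphi_0(t)=-\frac12\operatorname{dist}(t,\mathbb Z)^2$, and let $\psi_1$ be an even mollifier supported in $|t|\le N^{-200}$. Choose an even $\psi_2\in C_c^\infty(-4N^3,4N^3)$ with $\psi_2''=\frac12\psi_1*\varphi_0(\cdot/2)$ on $[-3N^3,3N^3]$, and with each derivative bounded by a power of $N$. Put $\varphi(t)=2(\psi_1*\psi_2'')(2t)$. For $|t|\le N^3$ this is an average of translates of $\varphi_0$ by at most $N^{-200}$. So $|\varphi'|\le\frac12$ there, and $\varphi''=-1$ at distance more than $N^{-200}$ from $\mathbb Z+\frac12$.

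Let $W_i(s,y)=\big(\psi_i(s-|y|)-\psi_i(s+|y|)\big)/|y|$, a smooth spherical wave. For $K\gg N^3$ put
\[
u(s,y)=KW_1(s,y+Ke_1)+KW_2(s,y-Ke_1).
\]
On $|y|\le N^3$, $u$ vanishes unless $|s\pm K|\le6N^3$. There it agrees in $C^3$, up to $O(N^{C_1}/K)$ with $C_1$ independent of $K$, with the sum of plane waves
\[
u_*=\psi_1(s-K-y_1)+\psi_2(s-K+y_1)-\psi_1(s+K+y_1)-\psi_2(s+K-y_1).
\]
Integrating by parts in the two cross terms, and using evenness, we find
\[
\tfrac12\int|\nabla\times(u_*e_2)|^2ds=\tfrac12\int|\partial_1u_*|^2ds=\text{const}+\varphi(y_1).
\]
Take $K$ to be a large power of $N$. The potential of $\nabla\times(ue_2)$ is then $\text{const}+\varphi(y_1)+O(N^{-3})$ in $C^2(|y|\le N^3)$.

Add two copies of this wave with the coordinates permuted cyclically, delayed by $4K$ and $8K$. On $|y|\le N^3$ the three waves act at disjoint times, so their potentials add. A translation in time gives \eqref{Abound} with $S=20K$.
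\end{proof}

\subsection{Parameters and data}
For large integers $n$ define
\begin{gather*}
r_n=4^{-n},\quad\lambda_n=2^{n^2},\quad N_n=\lceil(11/10)^n\rceil,\quad\tau_n=r_n^3,\quad a_n=(\lambda_n\tau_n)^{-1/2},\\
x_n=r_ne_1,\quad t_n=r_n+r_n^2,\quad t_{n,k}=t_n+k\tau_n,\quad\bar t_n=t_{n,N_n},\quad t_n^*=r_n+32r_n^2 .
\end{gather*}
We write $A\preceq B$ if $A\le2^{Cn}B$ with an absolute constant $C$. Fixed powers of $N_n$, $1/r_n$ and $\lambda_{n+1}/\lambda_n$ are $\preceq1$, whereas $2^{Cn}\lambda_n^{-c}\le N_n^{-2}$ for fixed $c>0$ and large $n$. Also $r_n\le N_n^{-2}$. We use levels $n_0\le n\le\bar n$, with $n_0$ large. \emph{No constant depends on $\bar n$.} When one level is under discussion we often drop its index.

The lens of level $n$ is the vacuum field $\LL_n=(-\partial_tA_n,\nabla\times A_n)$, where
\[
A_n(t,x)=a_n\sum_{k=1}^{N_n}\A_{N_n}\big(\lambda_n(t-t_{n,k}),\lambda_n(x-x_n)\big).
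\]
By \eqref{Abound}, for $0\le s\le1$ and $1<q<2$,
\begin{equation}\label{Lnorm}
\|\LL_n(t)\|_{H^s}\preceq\lambda_n^{s-1},\qquad\|\LL_n\|_{L^q_tL^\infty_x}\preceq C_q\lambda_n^{\frac12-\frac1q}.
\end{equation}
These bounds are summable in $n$ when $s<1$ and $q<2$.

Let $\mathsf M=\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$, whose norm is $\Lambda=(3+\sqrt5)/2$. Let $b_n\approx\Lambda^{N_n}$ be the lower left entry of $\mathsf M^{N_n}$. Level $n$ will turn a displacement $d_n$ into a momentum difference $\omega_n$, and will have mass $\mu_n$, where
\begin{equation}\label{tune}
\omega_n=\lambda_n^{-5/4},\qquad d_n=\frac{\tau_n\omega_n}{b_n},\qquad\frac{\mu_{n+1}\,\omega_{n+1}\,(r_n^2-r_{n+1}^2)}{4\pi(r_n-r_{n+1})}=d_n .
\end{equation}
Put $\mathcal B_n=\{|x-x_n|\le1/\lambda_n,\ |p|\le1/\lambda_n\}$ and $\eps_n=2\mu_n/|\mathcal B_n|$. Each of $d_n$, $\mu_{n+1}$ and $\eps_{n+1}$ equals $\Lambda^{-N_n}\lambda_n^{O(1)}$. Since $10/11>8/9$ and $\log\lambda_n=o(N_n)$, for $n\ge n_0$ we have
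\begin{equation}\label{small}
d_n\le\lambda_n^{-3},\qquad\sum_{m\ge n}\eps_m\le\lambda_n^{-2}d_n^{8/9},\qquad\sum_{m\ge n+2}\eps_m\le\lambda_n^{-2}d_n .
\end{equation}

Call $(g_n)_{n_0\le n\le\bar n}$ \emph{admissible} if $0\le g_n\le\eps_n\one_{\mathcal B_n}$ and $\int g_n=\mu_n$. We shield the finer levels from the Coulomb field $E^c=\nabla\Delta^{-1}\int g_n\,dp$ as follows. In the ball $|x|<\frac9{10}r_n$ it is the curl of $\mathcal V(x)=\int_0^1E^c(\theta x)\times\theta x\,d\theta$. Let $\vartheta$ be a fixed cutoff, supported in $|x|<\frac9{10}$ and equal to one on $|x|\le\frac45$, and set
\[
E^n_0=E^c-\nabla\times\big(\vartheta(x/r_n)\mathcal V\big).
\]
This field vanishes for $|x|\le\frac45r_n$. The correction has $H^2$ norm at most $2^{Cn}\mu_n\le\eps_n$.

Let $\kappa=1/\lambda_{\bar n}$. The \emph{first solution} is the regularized solution with $f_0=\sum g_n$ and field
\[
F=\sum_n(\LL_n+F^n).
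\]
Here $F^n$ has data $(\phi_\kappa*E_0^n,0)$ and is driven by the mollified current of the particles of level $n$, those issued from $g_n$. The \emph{second solution}, written with tildes, has the same data. In it, the particles of level $\bar n$ feel the additional force
\begin{equation}\label{seed}
2(-1)^{\bar n}d_{\bar n}\,t_{\bar n}^{-2}\,\one_{[0,t_{\bar n}]}(t)\,e_2 .
\end{equation}
Lemmas \ref{apriori} and \ref{motion} below hold for both solutions and all admissible data.

\subsection{Motion of the particles}
We recall the Li\'enard--Wiechert formula \cite[Chapter 14]{Jackson}. Let a unit charge rest at $Y(0)$ for $s<0$, and then follow $Y(s)$ with Lipschitz velocity $V$, $|V|\le\frac12$. Given $(t,x)$, define $s$, $D$ and $\nu\in\mathbb S^2$ by $x-Y(s)=D\nu$ and $D=t-s$. For $|x-Y(0)|<t$ the field is
\begin{equation}\label{LW}
E=\frac{(1-|V|^2)(\nu-V)}{4\pi D^2(1-\nu\cdot V)^3}+\frac{\dot V\cdot\nabla_v\Upsilon(\nu,V)}{4\pi D(1-\nu\cdot V)},\qquad\Upsilon(\nu,v)=\frac{\nu\times(\nu\times v)}{1-\nu\cdot v},
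\end{equation}
with $V$ and $\dot V$ evaluated at $s$. We call the two terms the velocity part and the radiation part. For $|x-Y(0)|>t$ the field is the initial Coulomb field. The sphere $|x-Y(0)|=t$ carries an additional layer of density $\Upsilon(\nu,V(0))/(4\pi t)$. Everywhere $B=\nu\times E$.

The field $F^n$ is obtained by integrating these fields against $g_n$, adding the free evolution of the shielding correction, and mollifying.

\begin{lemma}\label{apriori}
On $[0,1]$ all characteristics issued from $\bigcup\mathcal B_n$ satisfy $|P|\le\frac1{20}$ and $\int|\dot P|\,dt\le\frac1{20}$. Moreover $\|F^n_t\|_2+\|F_t^n\|_\infty\lesssim\eps_n$, and $F^n=0$ for $|x|+t\le\frac34r_n$.
\end{lemma}

\begin{proof}
Suppose $\int_0^t\|F\|_\infty\le\frac1{100}$. Up to time $t$ the bounds on $P$ then hold, so the spatial density of level $n$ is $O(\eps_n)$. Its mass is at most $\eps_n$, and Duhamel's formula gives the $L^2$ bound.

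Fix $x$. Particles with $D\in[D_0,D_0+\delta]$ lie, at time $t-D_0$, within $2\delta$ of the sphere of radius $D_0$ about $x$. So the distribution of $D$ under $g_n\,dz$ has density $O(\eps_nD^2)$. The velocity and Coulomb parts therefore contribute $O(\eps_n)$ to $F^n(t,x)$. The radiation part contributes at most $C\eps_n\int_0^t\sup_z|\dot V|\,ds\lesssim\eps_n$. The layers and the correction are also $O(\eps_n)$.

With \eqref{Lnorm} this gives $\int_0^t\|F\|_\infty\le\frac1{200}$ for large $n_0$. By continuity the bounds hold on $[0,1]$. The last claim is finite speed of propagation.
\end{proof}

Fix a level $n$ and a label $z\in\mathcal B_n$. We call the intervals $[t_{n,k}-4S/\lambda,t_{n,k}]$, $1\le k\le N$, the \emph{kicks}. Let $I(t)$ be the integral over $[0,t]$ of all forces on the particle except that of $\LL_n$. We use the variables
\[
y=\lambda(X-x_n),\qquad w=a^{-2}\big(P+A_n(t,X)\big),\qquad\iota=a^{-2}I .
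\]

\begin{lemma}\label{motion}
On $[0,t_n^*]$ we have $|X-x_n|\preceq\lambda^{-1}$ and $|P|+\int|\dot P|\preceq\lambda^{-1/2}$. Outside the kicks, $A_n$ vanishes near the particle, $|P|\preceq\lambda^{-1}$, and the total variation of $P$ is $\preceq\lambda^{-3/2}$. At the times $t_{n,k}$, $0\le k\le N$, we have $|y|\le4N^2$ and $|w|\le3N$.
\end{lemma}

\begin{proof}
We argue by continuity in the tube $|x-x_n|\le r_n^2$, $t\le t_n^*$. There $F^m=0$ for $m<n$, by Lemma \ref{apriori}. Also $\LL_m=0$ for $m\le n-2$. Indeed, in the tube $|x-x_m|+t\le r_m+33r_n^2<t_m$, while $|x-x_m|+t>t_m$ on the support of $A_m$.

For the remaining $m\ne n$ we have $|x-x_m|\ge r_m/2$ in the tube. A curve $X$ of speed at most $\frac12$ spends time at most $2^{Cm}/\lambda_m$ in the support of $A_m$. So \eqref{Abound} gives, for any such curve in the tube,
\begin{equation}\label{far}
\sum_{m\ne n}\int|\nabla^l\LL_m|(t,X)\,dt\le\sum_{m\ge n-1}2^{Cm}\lambda_m^{l-3/2}\preceq\lambda^{l-3/2}\qquad(l=0,1).
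\end{equation}
With Lemma \ref{apriori} and \eqref{small} we obtain $\int|\dot I|\preceq\lambda^{-3/2}$, and hence $|\iota|\preceq\lambda^{-1/2}$.

While $|y|<S$, the potential $A_n$ vanishes near the particle outside the kicks. At those times
\begin{equation}\label{flight}
\tau\dot y=w\,(1+a^4|w|^2)^{-1/2},\qquad\tfrac d{dt}(w-\iota)=0 .
\end{equation}
In the $k$-th kick we use the time $s=\lambda(t-t_{n,k})$ and the identity $\frac d{dt}(P+A_n)_i=V\cdot\partial_iA_n+\dot I_i$. They give
\[
\frac{dy}{ds}=V,\qquad\frac{d(w-\iota)_i}{ds}=a^{-1}V\cdot\partial_i\A,\qquad P=a^2w-a\A .
\]
The integral of $|\LL_n|$ over a kick is $\preceq a$. Thus if $|w|\le3N$ at its start, then $|P|\preceq a$ and $|w|\preceq1$ throughout. Expanding $V$ in $P$ gives
\begin{equation}\label{kick}
\frac{dy}{ds}=a\,\mathsf r_1(s,y,w),\qquad\frac{d(w-\iota)}{ds}=-\tfrac12\nabla|\A|^2(s,y)+a\,\mathsf r_2(s,y,w).
\end{equation}
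On this range of $w$, the functions $\mathsf r_i$ and their first derivatives in $(y,w)$ are $\preceq1$.

Up to errors $\preceq\lambda^{-1/2}$, the step from $t_{n,k-1}$ to $t_{n,k}$ therefore replaces $y$ by $y+w$, and then $w$ by $w-\nabla\Phi(y)$. On $[0,t_n]$ we have $|y|\le2$ and $|w|\le1$. Since $|\nabla\Phi|\le1$, induction gives $|w(t_{n,k})|\le1+2k$ and $|y|\le4N^2$ up to time $\bar t_n$. After $\bar t_n$ all pulses of $A_n$ recede at the speed of light, so \eqref{flight} holds until $t_n^*$. All the stated bounds follow, and the particle never leaves the tube.
\end{proof}

\subsection{Choice of the densities}
We now keep only particles that avoid the corners of the sawtooth. Which particles do so depends on the self-consistent field, so a fixed point is needed.

\begin{lemma}\label{Schauder}
There are admissible data such that, in the first solution, $y(t_{n,k},z)\notin\Sigma_{N_n}(1)$ whenever $g_n(z)>0$ and $1\le k\le N_n$.
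\end{lemma}

\begin{proof}
Let $\vartheta_n:\R^3\to[0,1]$ be Lipschitz, zero on $\Sigma_N(1)$ and one outside $\Sigma_N(2)$. Given admissible data, put
\[
c_n(z)=\one_{\mathcal B_n}(z)\prod_{k=1}^N\vartheta_n\big(y(t_{n,k},z)\big).
\]
The map $z\mapsto(y,w)(t_{n,k})$ is injective with Jacobian $\lambda^6\tau^3$, so the image of $\mathcal B_n$ has volume $\approx\tau^3\ge N^{-131}$. The set $\{|y|\le4N^2,\ |w|\le3N,\ y\in\Sigma_N(2)\}$ has volume $O(N^{-191})$. Summing over $k$ shows that $\int c_n\ge|\mathcal B_n|/2$.

Thus $(g_n)\mapsto(\mu_nc_n/\int c_n)$ maps the admissible data into themselves. These form a closed convex subset of a finite product of $L^1$ spaces. For fixed $\bar n$ the map is continuous. Its image is precompact, because the flows are uniformly Lipschitz. Schauder's theorem gives a fixed point.
\end{proof}

\section{Propagation of the perturbation}\label{secProp}

Fix the data of Lemma \ref{Schauder}. For a given label we now write $\xi=\tilde X-X$ and $\eta=\tilde P-P$. Let $\gamma_n=\sum_{m\ge n}N_m^{-1/2}$, and take $n_0$ so large that $\gamma_{n_0}\le\frac12$.

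\begin{proposition}\label{chain}
For $n_0\le n\le\bar n$ and every label with $g_n(z)>0$,
\begin{equation}\label{Hn}
\begin{gathered}
|\eta|\le\lambda_n^{-2}\ \text{ on }[0,t_n],\qquad\int_{t_n}^{\bar t_n}|\eta|\,dt\le N_n\tau_n\omega_n,\\
|\eta-(-1)^n\omega_ne_2|\le\gamma_n\omega_n\ \text{ on }[\bar t_n,t_n^*].
\end{gathered}
\end{equation}
\end{proposition}

The proof is a downward induction on $n$, and it needs two lemmas. The bound $\eps_n$ on the self-field of a cloud is much larger than the displacement $d_n$ to be detected. The first lemma shows that this field nevertheless acts almost identically in the two solutions.

\begin{lemma}\label{holder}
Let $t\le1$ and $0<\Delta\le1$. Suppose $|\xi|+|\eta|\le\Delta$ on $[0,t]$ for all labels with $g_n>0$. For each such label, and for $(F_*,\tilde F_*)$ equal to $(F^n,\tilde F^n)$ or to $(F^{n+1},F^{n+1})$,
\[
\Big|\int_0^t\big(\ell_{\tilde P}\tilde F_*(s,\tilde X)-\ell_PF_*(s,X)\big)ds\Big|\lesssim(\eps_n+\eps_{n+1})\Delta^{1/9}.
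\]
\end{lemma}

\begin{proof}
Write $\eps=\eps_n+\eps_{n+1}$ and let $0<\delta\le1$. Let $G,H$ be the functions in \eqref{Gid} for $F_*-\phi_\delta*F_*$. The field $F_*$ and its sources are $O(\eps)$ in $L^6$. By \eqref{CZ} and Morrey's inequality, $G$, $\nabla_pG$ and $H$ are uniformly $O(\eps\delta^{1/2})$ for $|p|\le1$. Along a characteristic,
\[
\ell_P(F_*-\phi_\delta*F_*)(s,X)=\tfrac d{ds}G(s,X,P)-\dot P\cdot\nabla_pG+H .
\]
By Lemma \ref{apriori} the integral of this expression is $O(\eps\delta^{1/2})$. The same holds with tildes.

For the mollified fields we have $\|\nabla\phi_\delta*F_*\|_\infty\lesssim\eps/\delta$. The Fourier transforms of the two currents of level $n$ differ by at most $C\mu_n(1+|k|)\Delta$ at frequency $k$. So Duhamel's formula gives $\|\phi_\delta*(\tilde F_*-F_*)\|_\infty\lesssim\eps\delta^{-4}\Delta$. The total is $O(\eps\delta^{1/2}+\eps\delta^{-4}\Delta)$, and we take $\delta=\Delta^{2/9}$.
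\end{proof}

The \emph{signal} received by a particle of level $n<\bar n$ is
\[
\mathcal S(t)=\int_0^t\ell_{\tilde P}(\tilde F^{n+1}-F^{n+1})(s,\tilde X)\,ds .
\]
For $n=\bar n$, let $\mathcal S(t)$ be the integral of \eqref{seed} over $[0,t]$.

\begin{lemma}\label{signal}
Suppose that $n=\bar n$, or that \eqref{Hn} holds at level $n+1$. Then, with the parameters of level $n$,
\begin{gather*}
\sup_{[0,t_n]}|\mathcal S|\preceq\lambda^{3/4}d,\qquad\int_0^{t_n}|\mathcal S|\,dt\lesssim d,\qquad\sup_{[t_n,\bar t_n]}\tau|\mathcal S|\lesssim N^{-2}d,\\
\Big|\int_0^{t_n}\mathcal S\,dt-(-1)^nd\,e_2\Big|\le(\gamma_{n+1}+CN^{-1})d .
\end{gather*}
\end{lemma}

\begin{proof}
The case $n=\bar n$ is immediate. Otherwise write $\mu=\mu_{n+1}$, $\omega=\omega_{n+1}$, $D_0=r_n-r_{n+1}$ and $\theta=r_n^2-r_{n+1}^2$. Then
\[
t_n-D_0=t_{n+1}+\theta,\qquad\frac{\mu\omega\theta}{4\pi D_0}=d,\qquad\mu\omega\approx\frac dr,\qquad\mu\lambda^{-3/2}\preceq\lambda^{-1/4}d .
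\]
The two solutions have the same data. Hence the Coulomb fields, the layers and the shielding corrections cancel in $\tilde F^{n+1}-F^{n+1}$, and only \eqref{LW} contributes. Mollification averages over translates of the receiving curve by at most $\kappa\le1/\lambda$. Fix one translate and one source label. In this proof $Y,V,P,\xi,\eta$ refer to that source, and we extend $V,P,\eta$ to negative times by their initial values.

By Lemma \ref{motion}, for $t\le\bar t_n$ and for either solution, the retarded time satisfies $s\le t_{n+1}^*$ and
\begin{equation}\label{ret}
|s-(t-D_0)|+|D-D_0|+|\nu-e_1|\preceq\lambda^{-1}.
\end{equation}
For $t\ge t_n$, both $s$ and $t-D_0$ exceed $\bar t_{n+1}+\theta/2$.

Call a function on $[0,\bar t_n]$ \emph{negligible} if it is $\preceq\lambda^{-1/2}$ everywhere, and $\preceq\lambda^{-3/2}$ both in $L^1$ and uniformly on $[t_n,\bar t_n]$. By \eqref{ret}, $|V(s)-V(t-D_0)|$ is at most the integral of $|\dot V|$ over an interval of length $\preceq\lambda^{-1}$ centered at $t-D_0$. By Lemma \ref{motion} and Fubini's theorem it is negligible. So is $|P(t-D_0)|^2$, because the kicks have total length $\preceq\lambda^{-1}$.

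\emph{The radiation part.} Let $V_r$ be the velocity of the receiver, so that $ds/dt=(1-\nu\cdot V_r)/(1-\nu\cdot V)$. Before $t_n$ we have $|V_r|\preceq\lambda^{-1}$, and the source has $\int|\dot V|\preceq\lambda^{-1/2}$. Over the retarded times of $[t_n,\bar t_n]$ the source has $\int|\dot V|\preceq\lambda^{-3/2}$. So, at a cost $\preceq\lambda^{-3/2}$, we may put $V_r=0$, $D=D_0$ and $\nu=e_1$ after changing variables from $t$ to $s$. The impulse up to time $t$ becomes
\[
\frac{\Upsilon(e_1,V(s))-\Upsilon(e_1,V(0))}{4\pi D_0}.
\]
Now $\Upsilon(e_1,V)=-P^\perp+O(|P|^2)$, where $\perp$ denotes the projection orthogonal to $e_1$. The difference of the two impulses is therefore
\begin{equation}\label{rad}
-\frac{\eta^\perp(t-D_0)}{4\pi D_0}+\text{a negligible function}.
\end{equation}

\emph{The velocity part.} The two retarded times differ by at most $2|\xi(s)|$. So the difference of the forces is bounded by
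\[
Cr^{-3}|\xi(s)|+Cr^{-2}|\eta(t-D_0)|+\text{a negligible function}.
\]
By \eqref{Hn}, $|\xi|+|\eta|\lesssim\lambda^{-2}$ before $t_{n+1}$. Up to $t^*_{n+1}$ we have $|\xi|\le\int|\eta|\lesssim r^2\omega$. Hence the difference of the impulses is $\preceq\lambda^{-3/2}$ for $t\le t_n-2r^2$, and is $O(\omega)$ on $[t_n-2r^2,\bar t_n]$. Its integral in time is $O(r^2\omega)$.

\emph{Conclusion.} By \eqref{Hn},
\[
\Big|\int_0^{t_{n+1}+\theta}\eta^\perp ds-(-1)^{n+1}\theta\omega e_2\Big|\le(\gamma_{n+1}+CNr)\,\theta\omega .
\]
We integrate over the sources, whose mass is $\mu$. The velocity part and the negligible functions contribute $O(rd)$ to $\int|\mathcal S|$. Since $r\le N^{-2}$, \eqref{rad} gives both integral estimates. Finally $|\mathcal S|\preceq\mu\lambda^{-1/2}\preceq\lambda^{3/4}d$ everywhere, and on $[t_n,\bar t_n]$ we have $\tau|\mathcal S|\lesssim\tau\mu\omega/r\lesssim rd$.
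\end{proof}

\begin{proof}[Proof of Proposition \ref{chain}]
By downward induction we may use Lemma \ref{signal} at level $n$. Put $u_k=\lambda d\Lambda^k$. By \eqref{tune}, $u_k\lesssim\lambda^{-1/4}$ for $k\le N$.

\emph{Step 1: the other forces.} For $k=0,1,\dots,N$ in turn, we make the bootstrap assumption that all labels with $g_n>0$ satisfy
\begin{equation}\label{boot}
|\xi|\le\lambda^{1/4}d\Lambda^k,\qquad|\eta|\le\lambda d\Lambda^k
\end{equation}
on an initial part of $[0,t_{n,k}]$. On that interval we claim that
\begin{equation}\label{Idiff}
|\tilde I-I-\mathcal S|\preceq\lambda^{-1/4}d\Lambda^k .
\end{equation}
To treat the lenses of the other levels, apply \eqref{far} along the curves $X+\theta\xi$, $0\le\theta\le1$. Their contribution is $\preceq\lambda^{-1/2}\sup|\xi|+\lambda^{-3/2}\sup|\eta|$. The fields $F^m$ and $\tilde F^m$ vanish along the paths for $m<n$. For $m\ge n+2$ they contribute $O(\lambda^{-2}d)$ in total, by Lemma \ref{apriori} and \eqref{small}. After subtracting $\mathcal S$, the levels $n$ and $n+1$ are covered by Lemma \ref{holder} with $\Delta=2u_k$. They contribute at most $C\lambda^{-2}d^{8/9}u_k^{1/9}\le\lambda^{-1}d\Lambda^k$. This proves \eqref{Idiff}.

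\emph{Step 2: reception.} Take $k=0$. On $[0,t_n]$ we have $\eta=\tilde I-I$ and $|\dot\xi-\eta|\preceq\lambda^{-2}|\eta|$. By \eqref{Idiff} and Lemma \ref{signal}, $|\eta|\preceq\lambda^{3/4}d$ and $|\xi|\lesssim d$. This improves \eqref{boot}, which therefore holds up to $t_n$. Since $d\le\lambda^{-3}$, the first bound in \eqref{Hn} follows. We also obtain
\begin{equation}\label{input}
|\xi(t_n)-(-1)^nd\,e_2|\le(\gamma_{n+1}+CN^{-1})d,\qquad\tau|\eta(t_n)|\lesssim N^{-2}d .
\end{equation}

\emph{Step 3: amplification.} Write $\delta y=\tilde y-y$, $\delta w=\tilde w-w$, and $\zeta_k=(\delta y,\delta w)(t_{n,k})$. By \eqref{input}, $|\zeta_0|\le2u_0$. Let $k\ge1$ and assume $|\zeta_{k-1}|\le3u_{k-1}$. On $[t_{n,k-1},t_{n,k}]$, as long as \eqref{boot} holds, \eqref{Idiff} and Lemma \ref{signal} give
\[
|\tilde\iota-\iota|=\lambda\tau|\tilde I-I|\lesssim N^{-2}u_k .
\]
By \eqref{flight}, the flight before the kick maps $(\delta y,\delta w)$ to $(\delta y+\delta w,\delta w)+O(N^{-2}u_k)$. Both differences are $O(u_k)$ during that flight.

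Let $\delta y_-$ and $\delta w_-$ be their values at the start of the kick. Subtract the two copies of \eqref{kick}, integrate, and take suprema over the kick:
\begin{align*}
\sup|\delta y-\delta y_-|&\preceq a\sup(|\delta y|+|\delta w|),\\
\sup|\delta w|&\preceq u_k+\sup|\delta y|+a\sup|\delta w| .
\end{align*}
Since $a\preceq\lambda^{-1/2}$, we can absorb terms and find $|\delta w|\preceq u_k$ and $|\delta y-\delta y_-|\preceq au_k$. Thus $|\xi|\lesssim d\Lambda^k$ on the whole step. Moreover
\begin{equation}\label{etasize}
\tau|\eta|\lesssim d\Lambda^k\ \text{ in the flight},\qquad|\eta|\preceq\lambda^{1/2}d\Lambda^k\ \text{ in the kick}.
\end{equation}
This improves \eqref{boot}, which therefore holds up to $t_{n,k}$.

During the kick, both $y$ and $\tilde y$ stay within a distance $\preceq\lambda^{-1/4}$ of $y_k=y(t_{n,k})$. Taylor's formula in \eqref{kick} gives
\[
\delta w(t_{n,k})=\delta w_--\nabla^2\Phi(y_k)\,\delta y_-+O(N^{-2}u_k).
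\]
By Lemmas \ref{lens} and \ref{Schauder}, $-\nabla^2\Phi(y_k)=\mathrm{Id}+O(N^{-2})$. Hence $|\zeta_k-\mathsf M\zeta_{k-1}|\le CN^{-2}u_k$. Summing these errors, we get
\begin{equation}\label{cat}
|\zeta_k-\mathsf M^k\zeta_0|\le CkN^{-2}u_k .
\end{equation}
In particular $|\zeta_k|\le3u_k$, which closes the induction on $k$.

\emph{Step 4: the output.} Each kick has length $\preceq\lambda^{-1}$. So \eqref{etasize} gives $\int_{t_n}^{\bar t_n}|\eta|\lesssim d\Lambda^N\lesssim\tau\omega_n$, which implies the second bound in \eqref{Hn}. At time $\bar t_n$ we have $\eta=a^2\delta w$. By \eqref{cat}, \eqref{input} and \eqref{tune},
\[
\eta(\bar t_n)=\frac{\omega_n}{d}\,\xi(t_n)+O(N^{-1}\omega_n).
\]
On $[\bar t_n,t_n^*]$ each of $P$ and $\tilde P$ varies by at most $2^{Cn}\lambda^{-3/2}\le N^{-1}\omega_n$. The relative error in the third bound is thus at most $\gamma_{n+1}+CN^{-1}\le\gamma_n$.
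\end{proof}

\section{Proof of the main theorem}\label{secEnd}

\begin{proof}[Proof of Theorem \ref{Main}]
(i) Integrating the inequality of Proposition \ref{MainIneq} gives
\[
\varrho(t)\le\varrho(0)^{\exp(-C\int_0^Ta^2)},
\]
and hence $\mathcal D\le C\delta^\theta$. If the data agree and have mass one, letting $\delta\to0$ gives uniqueness. Any positive mass reduces to this case by \eqref{scaling}, and zero mass is the vacuum Maxwell system.

For existence, let $f_0$ vanish for $|p|>R$, and solve the regularized system with data $(f_0,\phi_\kappa*F_0)$. As long as $t\le1$ and the momenta are at most $R+1$, the field is bounded in $L^2$. Formula \eqref{Duh} and the proof of \eqref{trace} then give $|P_t-P_0|\le C\sqrt t$, with $C$ independent of $\kappa$. So the momenta stay below $R+1$ on a fixed time interval, and Lemma \ref{compact} provides the solution.

(ii) Fix $n_0$ and let $\bar n\to\infty$ in the construction above. By \eqref{Lnorm}, and since $\|E_0^n\|_{H^1}\lesssim\eps_n$, the initial fields are bounded in $H^s$ for every $s<1$. The force \eqref{seed} tends to zero uniformly. Lemmas \ref{compact} and \ref{apriori} give, along a common subsequence, two weak solutions $(f,F)$ and $(\tilde f,\tilde F)$ on $[0,1]$. They have the same data, and their densities are bounded and supported in $\{|x|\le1,\ |p|\le1\}$.

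The bounds in $L^q_tL^\infty_x$ follow from \eqref{Lnorm} and Lemma \ref{apriori}. The function $F_t-e^{t\M}F_0$ is continuous in $L^2$, and it is bounded in $H^1$ by \eqref{Duh}. So $F\in C([0,1];H^s)$ for $s<1$, and likewise $\tilde F$. For fixed $s<1$ the size of the data tends to zero as $n_0\to\infty$.

It remains to separate the two solutions. Fix $n\ge n_0$. Take $\varphi\in C_c(\R^6)$, supported in $|x-x_n|\le r_n/4$, with $\varphi=(-1)^np\cdot e_2$ for $|x-x_n|\le r_n/8$ and $|p|\le1$. All speeds are at most $\frac1{20}$, so at time $t_n^*$ only particles of level $n$ meet the support of $\varphi$. For every $\bar n\ge n$, Proposition \ref{chain} shows that the approximate solutions satisfy
\[
\int\varphi\,(\tilde f_{t_n^*}-f_{t_n^*})\,dz=(-1)^n\int\eta(t_n^*,z)\cdot e_2\,g_n(z)\,dz\ge\tfrac12\mu_n\omega_n>0 .
\]
The lower bound does not depend on $\bar n$, so it passes to the limit. Since $t_n^*\to0$, the proof is complete.
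\end{proof}

\end{document}
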